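\documentclass[aps,pre,amsmath,amssymb,amsfonts]{revtex4}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Evolution to a singular measure is generic for flows with a H\"older continuous velocity gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time evolution of a smooth density carried by a compressible flow in a compact phase space. Singularities are known to form if a Green-Kubo integral for the sum of Lyapunov exponents is nonzero. This condition is not necessary, and it has not been proved to hold for a general flow. We replace it by a necessary and sufficient condition and prove that the latter is generic. For every $0<\alpha\leq 1/20000$ and in every dimension $d\geq2$, a generic $C^{1+\alpha}$ velocity field without zeros has no invariant density. The density then evolves to a singular measure both forward and backward in time. No hyperbolicity or decay of correlations is assumed. The same holds for time-periodic flows and for diffeomorphisms, where it was known in the $C^1$ topology. For these $\alpha$, this confirms a possibility raised by Avila and Bochi.
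\end{abstract}
\maketitle

A system that exchanges entropy with its surroundings is often modeled by a compressible flow in phase space. One expects such a flow to turn a smooth density into a singular measure. Fouxon \cite{Fouxon}, extending \cite{FF}, wrote the space-averaged sums of the forward and backward Lyapunov exponents as Green-Kubo integrals and showed that singularities form when these integrals do not vanish. That a general flow is non-degenerate in this sense was taken for granted. Converse statements hold for SRB measures without zero exponents \cite{Ruelle} and under fast relaxation \cite{JPR}, but fail in general. Here we give an exact form of the non-degeneracy condition, and then prove that a generic flow satisfies it. The singularity of the limit thus holds with no assumption on the dynamics.

Two earlier results come closest. Liv\v{s}ic and Sinai \cite{LS} showed that a generic smooth Anosov system has no invariant density. Avila and Bochi \cite{AB} removed hyperbolicity for maps, in the $C^1$ topology, and suggested that for diffeomorphisms the result might hold in higher topologies. To our knowledge this has remained open in $C^{1+\alpha}$ for every $\alpha>0$. Their proof changes the Jacobian by a fixed factor on arbitrarily small scales, while a H\"older bound allows only a change $\ell^\alpha$ on the scale $\ell$. Their theorem also covers expanding maps, for which its $C^{1+\alpha}$ version is false. A different mechanism is therefore needed.

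Several of our tools have precedents. We perturb on Rokhlin towers, as in \cite{AB}, and control close returns by random perturbations, as Kaloshin and Hunt do \cite{KH}. Semicontinuity of the ergodic projection is used in \cite{AB2,TL}. Tang and Li \cite{TL}, proving $C^1$-generic ergodicity of conservative maps, also use random affine perturbations whose linear part stays random when the trajectory is given. Our pair of random shears resembles the construction of \cite{LR}. The new steps are a lower bound on return distances in terms of the deformation, statement (B) below, and a count of repeated visits made in both directions of time, statement (C).

The phase space is a compact manifold without boundary, for instance a periodic box, of dimension $d\geq2$ and with a smooth volume of total mass one. A $C^1$ velocity field $v$ with divergence $\omega$ defines trajectories $q_t$, Jacobians $J_t$ and the evolution of a density $n$ by
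\begin{equation}
\partial_tq_t(r)=v(q_t(r)),\qquad J_t(r)=\exp\int_0^t\omega(q_s(r))\,ds,\qquad n(t,q_t(r))J_t(r)=n(0,r),
\end{equation}
where $q_0(r)=r$. The initial density is taken continuous and positive. An \emph{invariant density} is a nonzero, nonnegative, integrable stationary solution; no regularity is required of it. Let $\mathcal V^\alpha$ be the closure of the smooth fields in the $C^{1+\alpha}$ norm. It contains all $C^2$ fields. Our main result is the following.

\emph{Let $0<\alpha\leq1/20000$. Among the fields in $\mathcal V^\alpha$ without zeros, those that have no invariant density form a dense $G_\delta$ set. For such a field, all weak limits of the time-averaged density are singular, both forward and backward in time.}

We begin with the exact condition, which follows from classical ergodic theory. The operators $U_t\psi=J_t^{1/2}\,\psi\circ q_t$ form a unitary group on $L^2$, and $\psi\geq0$ is fixed by them exactly when $\psi^2$ is stationary. By the mean ergodic theorem, $\psi_T=T^{-1}\int_0^TU_t1\,dt$ converges as $T\to\pm\infty$ to the projection $\psi_v\geq0$ of $1$ on the fixed vectors. Put
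\begin{equation}
Z(t)=\int J_t^{1/2}dr=Z(-t),\qquad R(v)=\|\psi_v\|_2^2=\lim_{T\to\infty}\frac1T\int_0^TZ(t)\,dt .
\end{equation}
Since $\partial_tU_t1=U_t\omega/2$, we have $Z(0)=1$, $Z'(0)=0$ and $Z''(t)=-\int\omega\,U_t\omega\,dr/4$. The Laplace transform gives a formula of Green-Kubo type,
\begin{equation}
R(v)=1-\lim_{s\downarrow0}\frac1{4s}\int_0^\infty dt\,e^{-st}\int\omega(r)\,\omega(q_t(r))\,J_t^{1/2}(r)\,dr. \label{GK}
\end{equation}

\emph{The limit is singular if and only if $R(v)=0$.} Indeed, if $R>0$ then $\psi_v^2$ is an invariant density. Since $T^{-1}\int_0^TJ_{-t}\,dt\geq\psi_{-T}^2$, every limit of the time-averaged density dominates a positive multiple of it. Conversely, an invariant density $n_{st}$ gives $\int\psi_vn_{st}^{1/2}dr=\int n_{st}^{1/2}dr>0$, so there is none if $R=0$. Weak limits of time averages are invariant, and so are their absolutely continuous parts, which must then vanish. In this case also $Z(t)\to0$, and hence $J_{\pm t}\to0$ in measure, along a set of times of density one. Along these times the density tends in measure to zero at fixed points of space and to infinity on trajectories.

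For fixed $T$, the function $\psi_T\in L^2$ depends continuously on $v$, and
\begin{equation}
\|\psi_T-\psi_v\|_2^2=\|\psi_T\|_2^2-R(v). \label{pyth}
\end{equation}
So $R=\inf_T\|\psi_T\|_2^2$ is upper semicontinuous. Its zero set is a $G_\delta$, and by Baire's theorem its points of continuity are dense. It remains to exclude a continuity point $v_*$, without zeros, at which $R(v_*)>0$. At such a point Eq.~(\ref{pyth}), with $T$ large and fixed, gives
\begin{equation}
\|\psi_v^2-\psi_{v_*}^2\|_1\to0\quad\text{as } v\to v_* \text{ in }\mathcal V^\alpha. \label{stable}
\end{equation}
We show that no invariant density can be this stable.

We work with return maps in dimension $m=d-1$. Let $\Sigma\subset\mathbb R^m$ be bounded and open. Call an injective Borel map \emph{nonsingular} if it and its inverse preserve null sets. Write $3Q$ for the concentric triple of a cube $Q$. A nonsingular bijection $f$ of $\Sigma$ is \emph{admissible} if there is a constant $C$ such that almost every $x$ has the following two properties.

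(i) For some $c(x)>0$ and all $k\in\mathbb Z$, the ball $B(f^kx,c(x)/(1+k^2))$ lies in $\Sigma$. On it $f^{\pm1}$ are $C^2$, with $Df^{\pm1}$, $(Df^{\pm1})^{-1}$ and $D^2f^{\pm1}$ bounded by $C$.

(ii) For each dyadic cube $Q\ni x$ of sufficiently small side $\ell$, the first of the points $fx,f^2x,\dots$ that lies in $3Q$, if there is one, is farther than $\ell^4$ from $x$.

\medskip
(A) \emph{Let $f$ be admissible, with invariant density $\rho$. There are $C^2$ diffeomorphisms $h$, compactly supported in $\Sigma$ and arbitrarily $C^{1+\alpha}$-close to the identity, such that every invariant density $\rho'$ of $f\circ h$ obeys $\|\rho'-\rho\|_1\geq c_m\|\rho\|_1$. Here $c_m>0$ depends only on $m$.}
\medskip

Let us first derive the main result from (A). Choose finitely many disjoint smooth closed discs transverse to $v_*$, identified with disjoint balls of radius $3$ in $\mathbb R^m$. Let $\Sigma_b$ be the union of the concentric open balls of radius $b$. We arrange that every trajectory meets $\Sigma_1$ in bounded time. (Take a finite cover by flow boxes, subdivide their cross-sections, and shift the pieces along the flow to make them disjoint.) For all fields near $v_*$, the return times to $\Sigma_1$ are below some $\tau_1$, and those to $\Sigma_3$ exceed some $3\tau_0>0$.

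Take a smooth $v_0$ near $v_*$. It defines coordinates $(y,\tau)\in\Sigma_3\times[-\tau_0,2\tau_0]$ in which $v_0=\partial_\tau$. A compactly supported $C^2$ map $h$ close to the identity can be inserted in any given interval of $\tau$. To do so, let $\zeta(\tau)$ rise smoothly from $0$ to $1$ inside the interval and add to $v_0$ the field
\[
\zeta'(\tau)\,(h-\id)\circ[\id+\zeta(\tau)(h-\id)]^{-1}(y).
\]
This field is $C^2$, its $C^{1+\alpha}$ norm is $O(\|h-\id\|_{C^{1+\alpha}})$, and it composes the return map with $h$ on the right.

To obtain (ii), insert in $[\tau_0,2\tau_0]$ the map
\[
\tilde h=\id+\gamma\sum_Q\xi_Q\,\ell_Q^3\,\chi_Q\,e_1 .
\]
The sum runs over dyadic cubes of side $\ell_Q\leq1$ with $3Q\subset\Sigma_2$. The $\chi_Q$ are rescaled copies of one smooth function, equal to one on $Q$ and supported inside $3Q$. The $\xi_Q$ are independent and uniform on $[-1,1]$. Then $\|\tilde h-\id\|_{C^2}=O(\gamma)$, and we take $\gamma$ small.

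Fix $Q$, of side $\ell$, and all variables except $\xi_Q$. For $x\in Q$, the first return to $3Q$ is a function $Y(z)$ of $z=\tilde h(x)$ alone. Given $z$, the condition $|x-Y(z)|\leq\ell^4$ confines $\xi_Q$ to an interval of length $O(\ell/\gamma)$. Changing variables from $x$ to $z$, the expected measure of the points of $Q$ that violate (ii) at this scale is $O(\ell|Q|/\gamma)$. These bounds are summable over all $Q$. By the Borel-Cantelli lemma, almost every outcome gives (ii) for almost every $x$. Fix one such outcome and call the field $v_1$.

Let $z_j$, $j\in\mathbb Z$, be the successive crossings of $\Sigma_2$ by the $v_1$-trajectory of $x$. For almost every $b\in(1,2)$, the Borel-Cantelli lemma gives $\inf_j(1+j^2)\,\mathrm{dist}(z_j,\partial\Sigma_b)>0$. By Fubini's theorem one $b$ works for almost every $x$. Let $f$ be the return map of $v_1$ to $\Sigma=\Sigma_b$. Each return involves a bounded time and a bounded number of crossings. It is given by one local diffeomorphism, with uniform $C^2$ bounds, as long as no crossing passes over $\partial\Sigma_b$. Thus (i) holds and $f$ is admissible.

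The invariant measure $\psi_{v_1}^2dr$ has the form $\rho(y)\,dy\,d\tau$ on $\Sigma\times[-\tau_0,0]$, where $\rho$ is invariant under $f$ and $\|\rho\|_1\geq R(v_1)/\tau_1$. Insert in $[0,\tau_0]$ the map $h$ given by (A). The resulting field $v_2$ yields in the same way an invariant density $\rho'$ of $f\circ h$. Hence
\[
\|\psi_{v_2}^2-\psi_{v_1}^2\|_1\geq\tau_0\|\rho'-\rho\|_1\geq c_m\tau_0R(v_1)/\tau_1 .
\]
Both fields can be arbitrarily close to $v_*$, which contradicts Eq.~(\ref{stable}). This proves the main result, given (A).

We turn to the proof of (A). The first step is to find a scale on which a trajectory of length $N$ is nearly linear and does not come back to its starting point. For $x\in\Sigma$ put
\[
A_k=Df^k(x),\qquad \kappa_k=\|A_k\|\,\|A_k^{-1}\|,\qquad \Lambda=\max_{|k|\leq N}\kappa_k\|A_k\| .
\]
Thus $\kappa_k$ measures the anisotropy of the deformation. Below, $C$ and $c$ denote positive constants independent of $N$ and $x$.

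\medskip
(B) \emph{For almost every $x$, all $N\geq N_0(x)$ and every power of two $L\geq\max(N^4,\Lambda)$, the maps $f^k$ with $|k|\leq N$ are $C^2$ diffeomorphisms on $B(x,L^{-3})$. They obey $\|A_k^{-1}D^2f^k\|\leq L^2$ there, and}
\begin{equation}
|f^px-x|\geq L^{-28}/4,\qquad 1\leq p\leq N. \label{return}
\end{equation}

Since $\|A_k\|\leq L$, the first assertion implies that on the ball
\begin{equation}
\|A_k^{-1}Df^k(y)-I\|\leq L^2|y-x|,\qquad \|Df^k\|\leq2L,\qquad \|D^2f^k\|\leq L^3. \label{dist}
\end{equation}
We prove it by induction on $k>0$; for $k<0$ use $f^{-1}$. If it holds for $j<k$, the images of the ball under these $f^j$ lie within $2L^{-2}$ of $f^jx$, so (i) applies. The chain rule gives
\[
(Df^k)^{-1}D^2f^k=\sum_{j<k}(Df^{j+1})^{-1}(D^2f\circ f^j)[Df^j,Df^j].
\]
Each term is at most $C\|A_j^{-1}\|\|A_j\|^2\leq CL$. So $\Phi=A_k^{-1}Df^k$ satisfies $\|D\Phi\|\leq CNL\|\Phi\|$ and $\Phi(x)=I$. Gronwall's inequality gives $\|\Phi\|\leq2$, hence $\|D\Phi\|\leq L^2$.

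To prove Eq.~(\ref{return}), we first show that at a close return the derivative is close to the identity. Let $E_{k,L}$ consist of the points $x$ such that $f^k$ is $C^2$ with $\|D^2f^k\|\leq L^3$ on $B(x,L^{-3})$, and
\[
|f^kx-x|\leq2\sqrt m\,L^{-7},\qquad \|Df^k(x)-I\|\geq L^{-1}.
\]
Within $L^{-4}/2$ of such a point, some component of $f^ky-y$ has slope at least $1/(2L)$ in a fixed direction. So $E_{k,L}$ fills at most a fraction $CL^{-2}$ of this ball. Covering $E_{k,L}$ by such balls with bounded overlap gives $|E_{k,L}|\leq CL^{-2}$. This is summable over $1\leq k\leq L$ and powers of two $L$. Hence almost every $x$ avoids all these sets once $L$ is large.

Let $Q\ni x$ be the dyadic cube of side $L^{-7}$. If $f^px\notin3Q$, then Eq.~(\ref{return}) is clear. Otherwise let $k\leq p$ be the first return time to $3Q$. By the preceding paragraph, both $a=f^k$ and $a=f^p$ satisfy $\|Da-I\|\leq2/L$ on $B(x,L^{-4})$. Successive increments $a^{i+1}x-a^ix$ therefore differ by a relative amount at most $2/L$. For $i\leq N$ the iterates stay in the ball and
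\[
(i/2)\,|ax-x|\leq|a^ix-x|\leq2i\,|ax-x| .
\]
Applying this to both sides of $(f^k)^px=(f^p)^kx$ gives $|f^kx-x|\leq4|f^px-x|$. By (ii) the left side exceeds $L^{-28}$. This proves (B).

Next we divide the points into two types. Let $\nu=\rho\,dx$. Since $\int|\det Df^k|\,dx=|\Sigma|$, the Borel-Cantelli lemma gives $|\det A_k|\leq N^2$ for $|k|\leq N$, for almost every $x$ and large $N$. Call a time $0\leq k<N$ \emph{regular} if $|\det A_k|\geq1/N$. For $\nu$-almost every $x$ we have $|\det A_k|=\rho(x)/\rho(f^kx)$. By Birkhoff's theorem, the frequency of visits to $\{\rho\leq K\}$ exceeds $1/2$ for some $K=K(x)$. So for large $N$ at least $N/2$ times are regular. At a regular time $\|A_k\|\geq1/N$, so $\|A_k^{-1}\|\leq N\kappa_k$.

Call $x$ \emph{isotropic} if $\Lambda\leq N^4$ and $\kappa_k<N^{1/2}$ at all regular times. In this case let $L(x)$ be the least power of two not below $N^4$. Otherwise call $x$ \emph{anisotropic}. We claim that there is then a time $k_*$, with $0<|k_*|\leq N$, such that
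\begin{equation}
\kappa_{k_*}^8\geq\max\big(N^4,\Lambda,\|A_{k_*}^{-1}\|\big), \label{aniso}
\end{equation}
and we let $L(x)$ be the least power of two not below $\kappa_{k_*}^8$.

If $\Lambda\leq N^4$, take a regular time with $\kappa_{k_*}\geq N^{1/2}$; then $\|A_{k_*}^{-1}\|\leq\kappa_{k_*}^3$. If $\Lambda>N^4$, take a time at which $\Lambda$ is attained, so that $\Lambda=\kappa_{k_*}^2/\|A_{k_*}^{-1}\|$. This gives $\|A_{k_*}^{-1}\|\leq\kappa_{k_*}^2$. Also $1/\|A_{k_*}^{-1}\|\leq|\det A_{k_*}|^{1/m}\leq N^2<\Lambda^{1/2}$, so $\kappa_{k_*}^4>\Lambda$. This proves Eq.~(\ref{aniso}). In particular, anisotropic points occur only for $m\geq2$.

We now build disjoint towers. Put $\mathcal I=\{-N,\dots,0\}$ if $x$ is anisotropic with $k_*<0$, and $\mathcal I=\{0,\dots,N\}$ otherwise. Fix a small $\eta_0>0$ depending only on $m$. For large $N$ there is a set $X$ with $\nu(X)\geq\|\rho\|_1/3$ on which all the above holds and $\mathcal I$ is the same. By Lebesgue's differentiation theorem we may also require
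\begin{equation}
\int_Q|\rho-\rho(x)|\leq\eta_0\rho(x)|Q| \label{leb}
\end{equation}
for $x\in X$ and all dyadic cubes $Q\ni x$ of side below $1/N$.

To each $x\in X$ attach the dyadic cubes containing it of sides $L(x)^{-30}$ (large) and $L(x)^{-32}$ (small). In each of the two families keep only the maximal cubes, which are disjoint and cover $X$. By Eqs.~(\ref{return}) and (\ref{dist}), a large cube $Q$ does not meet $f^kQ$ for $0<|k|\leq N$. Each small cube $P$ lies in a large cube $\hat P$. For $|k|\leq N$, the diameter of $f^kP$ is less than the side of $\hat P$. So $f^kP$ meets at most $2^m$ large cubes that are at least as big as $\hat P$.

Mark the large cubes independently with probability $p_0=2^{-m-2}/N$. Retain $P$ if $\hat P$ is marked and no other marked cube at least as big as $\hat P$ meets any $f^kP$ with $0<|k|\leq N$. This has probability at least $p_0/2$. For retained $P$ and $P'$ we have $f^kP\cap P'=\emptyset$ whenever $0<|k|\leq N$. To see this, exchange $P$ and $P'$ if necessary so that $\hat P'$ is at least as big as $\hat P$, and use the retention rule, or the preceding paragraph if $\hat P'=\hat P$. By taking expectations we find a finite retained family with $\sum\nu(P)\geq p_0\nu(X)/3$.

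For each $P$ in this family let $B$ be the inscribed open ball. It inherits $L$, $A_k$ and the type from a point $x\in X$ that generated $P$. Give it the weight $W_B=\rho(x)|B|$. Then all the levels $f^kB$, $k\in\mathcal I$, of all the towers are disjoint, and by Eq.~(\ref{leb})
\begin{equation}
N\sum_BW_B\geq c\,\|\rho\|_1, \label{mass}
\end{equation}
where $c$ depends only on $m$.

In an isotropic tower the density can be changed during a single passage. An anisotropic tower may be too short for this. There we must follow many passages, with no information about what happens between them. The following random map of the unit ball $\mathbb B\subset\mathbb R^m$, $m\geq2$, is designed for that purpose.

Let $\vol$ be the normalized volume on $\mathbb B$, and let $\|\cdot\|$ denote the total variation norm on measures. Put $\eta=1/100$, and for small $\epsilon$ put
\[
\delta=\epsilon^{17},\qquad M=\lceil\epsilon^{-5}\rceil,\qquad \Delta=\mathrm{diag}(\delta^4,\delta,\dots,\delta).
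\]
Tile $\mathbb R^m$ by cubes of side $\delta^2$, and call \emph{cells} those contained in $|y|\leq1-\beta$. The \emph{core} of a cell is the concentric open cube of side $(1-\beta)\delta^2$. Fix $\beta=\beta(m)$ so that for small $\epsilon$ the complement $E_0$ of the cores has $\vol(E_0)\leq\eta$.

For the cell with center $a$, let $\chi_a$ be a rescaled copy of one smooth cutoff, equal to one on the core and supported inside the cell. Let $\varphi$ be smooth, equal to one on $[-1/2,1/2]^m$ and supported in $(-1,1)^m$. Writing coordinates as superscripts, define
\begin{eqnarray}
h_0(y)&=&y+\sum_a\chi_a(y)\big[\epsilon\delta^2\xi_a+\epsilon^2\sigma_a(y^1-a^1)\big]e_1,\nonumber\\
h_1(y)&=&y+\epsilon\delta^3\sum_{a\in\delta^3\mathbb Z^m}\xi'_a\,\varphi\big(\delta^{-3}(y-a)\big)e_1,\nonumber\\
h_2^{-1}(y)&=&y+\epsilon\delta\sum_{a\in\Delta\mathbb Z^m}\xi''_a\,\varphi\big(\Delta^{-1}(y-a)\big)e_m .
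\end{eqnarray}
The last two sums are restricted to $|a|\leq1-\beta/2$. The $\xi$, $\xi'$ and $\xi''$ are uniform on $[-1,1]$, the $\sigma$ are fair signs, and all are independent.

The derivatives of $h_0$, $h_1$ and $\Delta^{-1}h_2\Delta$ are $I+O(\epsilon)$. So the three maps are compactly supported diffeomorphisms of $\mathbb B$ with Jacobians $1+O(\epsilon)$, and $h_0$ preserves each cell. Their second derivatives, and those of their inverses, are $O(\delta^{-7})$. Only the last row of $Dh_2^{\pm1}-I$ is nonzero. Its first entry is $O(\epsilon\delta^{-3})$ and the others are $O(\epsilon)$. Put $H=h_2h_1h_0$.

\medskip
(C) \emph{Let $\epsilon$ be below a threshold that depends only on $m$. Let $F$ be any fixed nonsingular injection of a Borel subset of $\mathbb B$ into $\mathbb B$. With probability at least $1/2$, the map $G=F\circ H$ has no absolutely continuous invariant measure $\mu$ with $\|\mu-\vol\|\leq\eta$.}
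\medskip

Invariance includes that $G$ is defined $\mu$-almost everywhere. The Jacobian of $F$ means a fixed Borel version of its Radon-Nikodym derivative. The idea is that $h_1$ and $h_2$ prevent repeated visits to a cell, after which the signs in $h_0$ make the logarithm of the Jacobian a random walk.

Choose $x_0$ according to $\vol$, independently of $H$. For the visits $0\leq i<M$ write
\[
y_i=h_0x_i,\qquad z_i=h_1y_i,\qquad w_i=h_2z_i,\qquad x_{i+1}=Fw_i .
\]
Note that $z_i^1=w_i^1$ and $z_i^m=y_i^m$. Call $x_0$ \emph{tame} if $x_M$ is defined and the Jacobian of $G^M$ at $x_0$ lies in $[1/3,3]$. Define three graphs on the visits by joining $i$ and $j$ when
\[
\Gamma_1:\ |y_i-y_j|_\infty<2\delta^3,\qquad
\Gamma_2:\ |\Delta^{-1}(w_i-w_j)|_\infty<2,\qquad
\Gamma_3:\ |y_i-y_j|_\infty<2\delta^2 .
\]
The probability that $x_0$ is tame and one of the following two statements fails is $O(\epsilon)$.

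(a) If $|y_j|\leq1-3\beta/4$ and $j$ has no earlier $\Gamma_1$-neighbor, then $|w_j^1-w_i^1|\geq2M\delta^4$ for all $i<j$.

(b) If $|w_i|\leq1-3\beta/4$ and $i$ has no later $\Gamma_2$-neighbor, then $|y_i^m-y_j^m|\geq2M\delta^2$ for all $j>i$.

For (a), fix $x_0$, $h_0$ and $h_2$, and reveal $\xi'_a$ only when some $y_i$ enters the support of its term. Under the hypothesis of (a), the coefficient at a lattice point nearest to $y_j$ has not been revealed, and $\varphi=1$ in its term. So $z_j^1$ has conditional density at most $1/(2\epsilon\delta^3)$. It must avoid a known set of length at most $4M^2\delta^4$. Summing over $j$ gives the failure probability $O(M^3\delta/\epsilon)=O(\epsilon)$.

For (b), note that on the tame event the joint law of $H$ and $x_M$ is at most three times the product of the law of $H$ with $\vol$. We may therefore choose $x_M$ uniformly and independently, and run the trajectory backward, revealing the $\xi''_a$ as they are needed. Now $z_i^m$ has conditional density at most $1/(2\epsilon\delta)$ and must avoid a known set of length at most $4M^2\delta^2$. The same bound follows.

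Suppose that (a) and (b) hold and that $x_0$ lies in a cell. Let $V$ be the component of the visit $0$ in the union of the three graphs. All its points $y_i$ and $w_i$ lie within $O(M\delta)$ of that cell, so (a) and (b) apply to them. Let $N_1$, $N_2$ and $N_3$ be the numbers of components of the three graphs inside $V$.

A simple path has fewer than $M$ edges. So by (a), the first vertex of each $\Gamma_1$-component is the first vertex of its $\Gamma_2$-component. By (b), the last vertex of each $\Gamma_2$-component is the last vertex of its $\Gamma_3$-component. Finally, $\Gamma_1\subset\Gamma_3$. Hence
\begin{equation}
N_1\leq N_2\leq N_3\leq N_1 ,
\end{equation}
and $\Gamma_1$ and $\Gamma_3$ have the same components in $V$. If $x_j$ lies in the cell of $x_0$, then $0$ and $j$ are $\Gamma_3$-neighbors. They are therefore joined by a path in $\Gamma_1$, and $|x_j-x_0|\leq CM\delta^3$.

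Such a precise return is unlikely when $x_0$ lies in a core. Fix all variables except the $\xi_a$ of its cell. The first return to the cell is a function of $y_0$ alone. Given $y_0$, the requirement that this return be within $CM\delta^3$ of $x_0$ confines $\xi_a$ to an interval of length $O(M\delta/\epsilon)$. Let $E_1$ be the set of tame points in cores that return to their cell in fewer than $M$ steps. Changing variables from $x_0$ to $y_0$, we conclude that the expected volume of $E_1$ is $O(\epsilon)$.

Let $E_2$ be the set of points $x$ in cores with $|h_0x-x|>(1-\epsilon)\epsilon\delta^2$. Its expected volume is also $O(\epsilon)$. Call visit $i$ \emph{free} if $x_i\notin E_0\cup E_2$ and no other visit lies in its cell. At a free visit we can reverse $\sigma_a$ and shift $\xi_a$ within $[-1,1]$ so that $y_i$ is unchanged. The size of the shift is determined by $x_i$, which does not depend on $\xi_a$ or $\sigma_a$. So these operations preserve probability. They also commute and leave the whole trajectory unchanged.

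Consequently, given the trajectory and all variables outside the cells of the free visits, the signs of those cells are independent and fair. The Jacobian of $G^M$ is a fixed number times $\prod(1+\epsilon^2\sigma_a)$, taken over these cells. Tameness allows only $O(\epsilon^{-2})$ values for the number of positive signs. If there are at least $M/2$ free visits, each value has probability $O(M^{-1/2})$. So the set $E_3$ of tame points with at least $M/2$ free visits has expected volume $O(\epsilon^{1/2})$.

By Markov's inequality, with probability at least $1/2$ the set $E=E_0\cup E_1\cup E_2\cup E_3$ has volume at most $2\eta$. Fix such an $H$, and suppose that $\mu$ exists, with density $u$. Then $\mu(E)\leq3\eta$ and $\mu\{|u-1|>1/2\}\leq3\eta$. The Jacobian of $G^M$ equals $u/(u\circ G^M)$ at $\mu$-almost every point, so the points that are not tame have measure at most $6\eta$.

The points that return to their cell in fewer than $M$ steps thus have measure at most $9\eta$. The same holds for $G^{-1}$, because the first return map of each cell preserves $\mu$. By invariance, each given visit fails to be free on a set of measure at most $21\eta$. So the points with fewer than $M/2$ free visits have measure at most $42\eta$. Every other point is in $E_3$ or is not tame. This gives $\mu(\mathbb B)\leq51\eta<1-\eta$, a contradiction, and proves (C).

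We can now construct $h$. For each tower we choose compactly supported diffeomorphisms $\theta_k$ of $B$, $k\in\mathcal I$, and set $h=f^k\theta_kf^{-k}$ on $f^kB$. Outside the towers $h=\id$. We identify $B$ with $\mathbb B$ by a similarity, and every $\theta_k$ not specified below is the identity.

For an isotropic tower, fix a smooth compactly supported flow $\phi_s$ on $\mathbb B$ such that $\phi_1$ does not preserve volume. Put $N'=\lfloor N/4\rfloor$, choose regular times $k_1<\dots<k_{2N'}$, and take $\theta_{k_i}=\phi_{1/N'}$.

For an anisotropic tower, put $\epsilon=\kappa_{k_*}^{-1/51}$, so that $\delta^{-3}=\kappa_{k_*}$. Take for $e_1,\dots,e_m$ the right singular directions of $A_{k_*}$, in decreasing order of the singular values. If $k_*>0$, set $\theta_0=h_1h_0$ and $\theta_{k_*}=h_2$. If $k_*<0$, use the inverses of these two maps. Different towers get independent random variables.

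Let us check that $h$ is close to the identity. At every level used, $\|A_k^{-1}\|\leq L$ and
\begin{equation}
\|A_kD\theta_kA_k^{-1}-I\|\leq CL^{-1/408}. \label{small}
\end{equation}
In an isotropic tower the left side is at most $C\kappa_k/N\leq CL^{-1/8}$. In an anisotropic tower it is $O(\epsilon)$. This is clear for $k=0$. For $k=k_*$, conjugation by $A_{k_*}$, written in the singular bases, divides the first entry of the last row by $\kappa_{k_*}=\delta^{-3}$ and does not enlarge the other entries of that row.

The radius of $B$ is $L^{-32}/2$, so $\|D\theta_k\|\leq L$ and $\|D^2\theta_k\|\leq L^{33}$. By Eq.~(\ref{dist}), $Df^k=A_k(I+O(L^{-30}))$ on $B$. On $f^kB$ we therefore have $\|Df^{-k}\|\leq2L$ and $\|D^2f^{-k}\|\leq8L^6$. The chain rule and Eq.~(\ref{small}) give, on this level,
\[
\|Dh-I\|\leq CL^{-1/408},\qquad \|D^2h\|\leq CL^{36}.
\]
By interpolation, this piece of $h-\id$ has $C^{1+\alpha}$ norm at most $CL^{36\alpha-(1-\alpha)/408}$. The exponent is negative for $\alpha\leq1/20000$. The pieces have disjoint supports, so the norm of their sum is at most a fixed multiple of the largest norm. Since $L\geq N^4$, it tends to zero as $N\to\infty$, for all values of the random variables.

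It remains to compare the densities. The map $g=f\circ h$ sends $f^kB$ onto $f^{k+1}B$, so a trajectory can enter a tower only through its lowest level. Transported to $B$, the first return map to the lowest level of an anisotropic tower is thus $FH$ if $k_*>0$, and $FH^{-1}$ if $k_*<0$. Here $F$ is a nonsingular injection that depends only on the other towers. In the second case the inverse return map is conjugate by $H$ to $F^{-1}H$.

Condition on the other towers and apply (C) to $F$ or to $F^{-1}$, respectively. Call the tower \emph{successful} if the event $\vol(E)\leq2\eta$ in the proof of (C) occurs. Count all isotropic towers as successful. Each tower succeeds with probability at least $1/2$, so we can fix an outcome in which the successful towers carry at least half of $\sum W_B$.

Let $\rho'$ be any invariant density of $g$. Pull back $\rho'dx$ from $f^kB$ to $B$ by $f^k$, divide by $W_B$, and call the result $\mu_k$. Invariance gives $\mu_{k+1}=(\theta_k)_*\mu_k$. Since $\rho$ is invariant under $f$, Eq.~(\ref{leb}) gives
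\begin{equation}
\int_{f^kB}|\rho'-\rho|\geq W_B\big(\|\mu_k-\vol\|-C\eta_0\big). \label{level}
\end{equation}

In a successful anisotropic tower, the measure on the lowest level is invariant under the return map. The two nontrivial $\theta_k$ have Jacobians $1+O(\epsilon)$. So (C) gives $\|\mu_k-\vol\|\geq\eta-O(\epsilon)$ on all levels. In an isotropic tower $\mu_{k_{i+N'}}=(\phi_1)_*\mu_{k_i}$ for $i\leq N'$, so
\[
\|\mu_{k_i}-\vol\|+\|\mu_{k_{i+N'}}-\vol\|\geq\|(\phi_1)_*\vol-\vol\|>0 .
\]
In both cases $\|\mu_k-\vol\|\geq c$ on at least $N'$ levels. This constant and the one in Eq.~(\ref{level}) depend only on $m$, and we choose $\eta_0$ so that $C\eta_0\leq c/2$. Summing Eq.~(\ref{level}) over these levels and using Eq.~(\ref{mass}) gives $\|\rho'-\rho\|_1\geq c_m\|\rho\|_1$. This proves (A), and with it the main result.

The result carries over to two other classes of systems. \emph{For the same $\alpha$, on any compact manifold without boundary of dimension at least one, a generic time-periodic $C^{1+\alpha}$ velocity field of given period has no time-periodic density, and a generic $C^{1+\alpha}$ diffeomorphism has no invariant density.} Each space is again the closure of its smooth elements, and the time-periodic fields may have zeros.

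A periodic field $v(t,r)$ is the steady field $(1,v)$ on the product of the manifold with a circle. Approximate it by a field $(a,u)$ that has no invariant density. Then $(1,u/a)$ has none either, since a time change multiplies invariant densities by $a$. This proves density, and the $G_\delta$ property is inherited.

For diffeomorphisms, the $G_\delta$ property follows as before, with sums in place of time integrals. For density, approximate the suspension field of a smooth diffeomorphism by fields without invariant density. Their return maps have no invariant density. The return map depends continuously on the field in $\mathcal V^\alpha$: along a convergent sequence of fields, its derivatives converge uniformly and share a modulus of continuity $o(\ell^\alpha)$, so they converge in $C^\alpha$. The return maps therefore lie in the closure of the smooth maps and approximate the given one.

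Two flows on the torus, with coordinates $(x,y)$, show how the condition $R=0$ differs from the one based on the two sums of Lyapunov exponents. For $v=(1,\sin^3y)$, the divergence tends to zero along every trajectory in both directions of time. Both Green-Kubo integrals of \cite{Fouxon} vanish, yet the density concentrates on the circle $y=\pi$. For $v=(1,(1+\cos y)\sin y)$, the forward sum is $0$ and the backward sum is $-2$ almost everywhere. So one sum can vanish without the other, as was anticipated in \cite{Fouxon}. The sums describe the exponential rates at which singularities form. Whether they form is decided by Eq.~(\ref{GK}), and the answer is the same in both directions of time.

We have not shown that the sums are generically negative, so the singularities obtained here may form more slowly than exponentially. The bound on $\alpha$ has not been optimized, but the argument needs $\alpha$ to be small, and it does not reach the $C^2$ or $C^\infty$ topology. Steady fields with zeros are also not covered, because the uniform bounds in (i) can fail for trajectories that pass near a saddle. These cases remain for future work.

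\end{document}
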